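# Linear estimates for solutions of arbitrary quadratic equations in free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solvable quadratic equation in a free group, orientable or not, standard or not, has a solution in which each variable has length at most $\kappa s$. Here $s$ is the total length of the coefficients and $\kappa$ is an absolute constant. For standard equations we give small explicit constants, which are optimal in the case of one coefficient. We deduce Negami's conjecture on joint crossing numbers.

## 1. Introduction

An equation is quadratic if each variable occurs in it exactly twice. Work on such equations in free groups goes back to Malcev [10]. Their solvability is decidable [2] and NP-complete [6]. Throughout, $s$ denotes the sum of the lengths of the coefficients.

Kharlampovich and Vdovina [7] showed that a solvable standard equation has a solution with values of length at most $2s$ in the orientable case and $12s^4$ in the non-orientable case. For an arbitrary equation in $n$ variables, Lysenok and Myasnikov [9] obtained $40ns$ and $150n^2s$ respectively.

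The same problem has been studied for curves on surfaces. Lazarus, Pocchiola, Vegter and Verroust [8] constructed short canonical systems of loops on orientable surfaces. Fuladi, Hubard and de Mesmay [4] constructed them on non-orientable surfaces, with each loop crossing each edge at most 30 times. This yields a linear estimate for $x_1^2\cdots x_g^2C=1$. For systems of loops of arbitrary shape, the known estimates lose a factor proportional to the genus [4, 12]. We remove this factor.

**Theorem 1.** *A solvable standard equation (1) has a solution with the following bounds.*

*(a) In the orientable case, $|x_i|,|y_i|\le s$ and $|z_j|\le 2s$.*

*(b) In the non-orientable case, all values have length at most $8s$, and at most $2s$ if there is one coefficient.*

*For one coefficient, the constants $1$ in (a) and $2$ in (b) are optimal in free groups of rank at least $5$.*

**Theorem 2.** *There is an absolute constant $\kappa$ such that every solvable quadratic equation in a free group has a solution in which each variable has length at most $\kappa s$.*

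Negami [12] showed that two graphs embedded in a surface of genus $g$ can be superimposed with $O(g|E(G_1)||E(G_2)|)$ crossings (see [4] for the non-orientable case). He conjectured that the factor $g$ is unnecessary. Matoušek, Sedgwick, Tancer and Wagner [11] proved the analogous bound for curves on planar surfaces.

**Theorem 3.** *If $G_1,G_2$ are graphs embedded in a closed surface, there is a homeomorphism $h$ of the surface such that each edge of $G_1$ crosses $h(G_2)$ at most $4\kappa|E(G_2)|$ times. In particular, Negami's conjecture holds.*

Theorem 2 has the optimal order of growth, but our $\kappa$ is enormous. We do not determine the best constants for standard equations with several coefficients.

The proof of Theorem 2 is an induction on the genus $g$. We cut the surface into pieces of genus about $g/k^2$ in two ways. In the first, each variable meets $O(k\log k)$ pieces. In the second, most pieces carry at most $k^{-1.005}s$ letters; the exponent exceeds $1$ because $e^2<8$. The exceptional pieces of the second decomposition are matched with special pieces of the first, which each variable meets at most once. A related square-root estimate, for cut systems of hyperbolic surfaces, is due to Parlier [14].

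## 2. Quadratic equations

Let $F$ be a free group with a fixed basis. A *standard* equation has one of the forms
$$\prod_{i=1}^g[x_i,y_i]\cdot D_1\cdots D_{m-1}C_m=1,\qquad \prod_{i=1}^g x_i^2\cdot D_1\cdots D_{m-1}C_m=1,\tag{1}$$
where $D_j=z_j^{-1}C_jz_j$. The first is *orientable*. The second, in which $g\ge1$, is *non-orientable*.

An *arc system* on a compact connected surface is a finite set of disjoint, properly embedded arcs. Parallel and trivial arcs are allowed. Write a quadratic equation around a polygon, insert a side labelled $1$ at every corner, and glue the sides labelled by the same variable. This gives a surface $S$ on which the variables form an arc system. Solutions correspond to maps from $S$ to the rose of $F$ that read the prescribed words on $\partial S$.

Make such a map transverse to the midpoints of the petals, and discard the closed curves in their preimage. There remain $s/2$ labelled, co-oriented *letter arcs*. They define a map with the same boundary values, under which a path reads the letters of the arcs it crosses.

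A *quadratic word* $w$ is a word in which each symbol occurs twice. Each symbol has a value in $F$, and $\|w\|$ is the sum of the lengths of these values over all occurrences. A symbol is *twisted* if its two exponents agree, and $w$ is *orientable* if no symbol is twisted. Over $\mathbb F_2$, put $\langle a,a\rangle=1$ if $a$ is twisted, put $\langle a,b\rangle=1$ if the occurrences of $a$ and $b$ alternate, and put $0$ otherwise. The rank of this form, called the *rank* of $w$, is the Euler genus of the closed surface defined by $w$. A word of rank $0$ has value $1$.

The next lemma follows the method of Culler [3] and Ol'shanskii [13], as used in [7].

**Lemma 1.** *If (1) is solvable, then $C_m$ is the value of a word $W$ consisting of at most $s$ letters and of the symbols $C_1^{\pm1},\dots,C_{m-1}^{\pm1}$, each occurring once. Deleting these symbols leaves a word $W_0$ which becomes quadratic when its letters are suitably paired. For an orientable equation, all exponents of the $C_j$ are $-1$, and $W_0$ is orientable of rank at most $2g$. For a non-orientable equation, the rank is at most $g$, and is less than $g$ if $W_0$ is orientable.*

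*Proof.* The letter arcs pair the letters of the coefficients. Write the coefficients around discs and glue according to this pairing. The resulting closed surfaces are the components of a neighbourhood of $\partial S$ and the letter arcs, capped off. So their total Euler genus is at most that of $S$. It is strictly smaller if they are all orientable and $S$ is not.

Start with $W=C_m$, spelled in letters. If a letter $a$ of $W$ is paired with a letter of an unused coefficient $C_j=ua^{\mp1}v$, replace $a$ by $vC_j^{-1}u$ or $u^{-1}C_jv^{-1}$ respectively. If there is no such letter, append the letters of an unused $C_j$, followed by the symbol $C_j^{-1}$. At the end, $W_0$ defines the connected sum of the glued surfaces. ∎

If all exponents are $-1$, we remove the symbols, in any prescribed order, by the identity
$$(uC_ju^{-1})\cdot uC_j^{-1}v=uv.\tag{2}$$
This gives $D_1\cdots D_{m-1}C_m=W_0$. Each $z_j^{-1}$ and each $D_j\cdots D_{m-1}C_m$ is a subsequence of $W$, so has length at most $2s$.

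## 3. Proof of Theorem 1

We use the classical cut-and-paste identity (compare [1, 7])
$$a\,u\,b\,v\,a^{-1}u'\,b^{-1}v'=pqp^{-1}q^{-1}\cdot u'vuv',\qquad p=aubu'^{-1},\quad q=u'va^{-1}.\tag{3}$$
The rank of $u'vuv'$ is two less than that of the original word.

**Lemma 2.** *An orientable quadratic word $w$ of rank $2g$ is a product of $g$ commutators of elements of length at most $\|w\|$.*

*Proof.* If the first symbol $a$ alternates with some $b$, apply (3) and induction. Otherwise $w=aw_1a^{-1}w_2$ with $w_1,w_2$ quadratic. Apply induction to both, and conjugate the entries for $w_1$ by $a$. ∎

A conjugate of (3) removes any alternating pair. Hence, by Lemma 1, every product $K$ of $g$ commutators has a *chain* $K=K^{(0)},\dots,K^{(g)}=1$, in which $|K^{(i)}|\le|K|$ and each $K^{(i)}(K^{(i+1)})^{-1}$ is a commutator.

For squares we must keep the remaining word non-orientable. The same difficulty occurs in sorting by reversals [4, 5].

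**Lemma 3.** *A non-orientable quadratic word $w$ of rank $g$ is a product of $g$ squares of elements of length at most $2\|w\|$.*

*Proof.* Call a symbol $e$ *orienting* if $\langle e,b\rangle=\langle b,b\rangle$ for all $b$. Let $\Phi(w)$ be $\|w\|$ plus $2|a|$ for each non-orienting symbol $a$. Then $\Phi(w)\le2\|w\|$. We prove the bound $\Phi(w)$ by induction on the number of symbols, and then on the number of untwisted symbols.

A twisted symbol $a$ can be removed in two ways:
$$u\,a\,v\,a\,u'=(uavu^{-1})^2\cdot uv^{-1}u'=uv^{-1}u'\cdot(u'^{-1}vau')^2.$$
The two roots have total length at most $2\|w\|$, so one of them has length at most $\|w\|$. The form of $uv^{-1}u'$ is $\langle b,c\rangle+\langle a,b\rangle\langle a,c\rangle$. It has rank $g-1$, and orienting symbols remain orienting. The new word is non-orientable unless $a$ was orienting. This gives the induction step if $g=1$, or if some twisted symbol is not orienting.

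Otherwise all twisted symbols are orienting and, since $g\ge2$, some symbol is untwisted. By symmetry we may assume that $w$ contains a subword $ea$ with $e$ twisted and $a$ untwisted. Note that $a$ is not orienting. Put $e'=ea$, so that the other occurrence of $e$ becomes $e'a^{-1}$. The new word $w'$ has the same value, and $\|w'\|\le\|w\|+2|a|\le\Phi(w)$. Its form is obtained by replacing the basis vector $a$ by $a+e$. So $a$ is now twisted, and orienting symbols remain orienting.

If $a$ is orienting in $w'$, then $\Phi(w')\le\Phi(w)$ and induction applies. If not, remove $a$ as above. The remaining word is non-orientable, and its $\Phi$ is at most $\Phi(w)$. ∎

*Proof of the bounds.* Part (a) follows from Lemmas 1 and 2 and (2).

In (b), if $W_0$ is orientable, append to $W$ the square of a new symbol with value $1$. Lemma 3 shows that $W_0$ is a product of $g$ squares of elements of length at most $2s$. This settles the case $m=1$.

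In general write $W_0=y^2Y$, where $y^2$ is the first square. Obtain $U$ from $W$ by deleting the symbols $C_j$ with exponent $-1$. Put $b=W_0^{-1}yW_0$ and $f=UW_0^{-1}y$, so that $|b|\le4s$ and $|f|\le5s$. Then
$$C_m=W\,b\,U^{-1}f\,Y.$$
Each $C_j^{-1}$ with $j<m$ occurs exactly once in $W$ or $U^{-1}$. Remove these occurrences by (2). The conjugators have length at most $2s+4s+2s$, and what remains is $UbW_0^{-1}fY=f^2Y$. ∎

*Proof of optimality.* For distinct basis letters, consider
$$[x_1,y_1][x_2,y_2]=[a,b]\,d^N[a',b']d^{-N},\qquad x_1^2x_2^2x_3^2=e^2d^N[a,b]d^{-N}.$$
Both are solvable, and $s=2N+O(1)$. Let $H$ be the subgroup generated by a solution.

In the Stallings graph of $H$, the right side passes each edge an even number of times. So it uses one edge for each letter other than $d$, and these edges are loops. Their number equals the number of variables. Comparing ranks, the graph consists of these loops and an embedded path $d^N$. In the first equation, some value therefore has length at least $2N$.

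In the second equation, $H=\langle e\rangle*L$ with $L=d^N\langle a,b\rangle d^{-N}$. Suppose each $x_i$ has at most one syllable $P_i$ from $L$. The $P_i$ generate $L$, and their images in $L/L'\cong\mathbb Z^2$ sum to zero. So no proper consecutive product in the sequence $P_1,P_1,P_2,P_2,P_3,P_3$ is trivial. The right side has only one syllable from $L$, so all five powers of $e$ between these terms are trivial. Then each $x_i$ has exponent sum $0$ in $e$, which is impossible. Hence some value has length at least $4N$. ∎

## 4. Pieces of a surface

In Sections 4–6 surfaces are oriented, and homology is taken over $\mathbb F_2$.

The genus of a ribbon graph is the sum of the genera of its components. It is half the rank of the intersection form on the cycle space. Deleting an edge lowers it by at most one. By deleting edges that separate different boundary circles, we can give each component one boundary circle without changing the genus.

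Given an arc system, add auxiliary arcs until the surface is cut into discs. The dual ribbon graph is a *spine*. Its edges have length $1$ if dual to the given arcs, and $0$ otherwise.

A *piece* is a subsurface with one boundary circle. Its *segments* are the components of its intersection with the arcs, and its *load* is their number. A *bunch* is a family of disjoint pieces; its genus and load are the corresponding sums. We discard pieces of genus $0$.

Thickening a subgraph $H$ of a spine, after the deletions just described, gives a bunch of the same genus. Its load is at most the length of $H$, and each arc has at most one segment in it.

The genus of the complement of a bunch is its *defect*. Using a spine of the complement, we can *complete* any bunch by one more piece whose genus is the defect. An arc with $\lambda$ segments in the bunch has at most $\lambda+1$ in the new piece.

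Let $S$ have one boundary circle, with a base point on it. A *loop of an arc* is obtained by joining each end to the base point along one of the two boundary paths. Let $N(g)$ be the least number with the following property.

> For every such $S$ of genus $h\le g$, every arc system on $S$, and every product $K\in F$ of $h$ commutators, there is a homomorphism $\varphi:\pi_1S\to F$ with $\varphi(\partial S)=K$ and $|\varphi(a)|\le N(g)|K|$ for all loops $a$ of the arcs.

We have $N(0)=0$, and $N(g)$ is finite. Indeed, take $2g$ arcs, disjoint from the system, that cut $S$ into a disc. They are the variables of an orientable quadratic equation, to which the bound of [9] applies. Every other arc is homotopic to a part of the boundary of the disc.

**Lemma 4.** *Consider an arc system on a planar surface with boundary circles $\partial_0,\dots,\partial_q$, based on $\partial_0$. After renumbering $\partial_1,\dots,\partial_q$, there are base paths to these circles such that the resulting loops $d_1,\dots,d_q$ are free generators with product $\partial_0$. Moreover, each arc, closed up along the circles and the base paths, equals $(d_1\cdots d_i)^{-1}(d_1\cdots d_j)$ for some $i,j\ge0$.*

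*Proof.* Join the circles in a tree rooted at $\partial_0$, using arcs disjoint from the system. Cutting along these arcs gives a disc. Walk around its boundary, and number the circles in the order in which they are completed. The base path of a circle is the walk up to the first arrival there, with the tours of completed subtrees omitted.

The walk up to any point is then homotopic to some $d_1\cdots d_i$, followed by a base path and a part of a circle. The whole walk is null-homotopic, and each arc is homotopic to a portion of it. ∎

**Lemma 5.** *Let $K=t_0K_1t_1\cdots K_qt_q$, where $t_0\cdots t_q=1$ and $K_j$ is a product of $g_j$ commutators. Let $S$ have one boundary circle and genus $\sum g_j$. For every arc system there is $\varphi$ with $\varphi(\partial S)=K$ such that all loops of arcs satisfy*
$$|\varphi(a)|\le2\sum N(g_j)|K_j|+2\sum|t_j|+2|K|.$$

*Proof.* We may assume that all $g_j>0$. Deleting edges from a spine gives nested pieces $S=S_0\supset\dots\supset S_{q-1}$, whose genera drop by $g_1,g_2,\dots$, and in each of which an arc has at most one segment. Take a path from $\partial S$ to $\partial S_{q-1}$ parallel to an arc, possibly an auxiliary one. Cut $S_{j-1}\setminus S_j$ along this path to get $L_j$, and put $L_q=S_{q-1}$.

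Then $\pi_1S$ is the free product of the $\pi_1L_j$, and $\partial S=\partial L_1\cdots\partial L_q$. Up to a factor $\partial S^{\pm1}$ at each end, a loop of an arc has the form $u_1u_2\cdots u_ju'_{j-1}\cdots u'_1$, where $u_i,u_i'$ are loops of segments in $L_i$.

On $\pi_1L_j$ take the homomorphism provided by $N(g_j)$ for $K_j$, conjugated by $t_0\cdots t_{j-1}$. Consecutive conjugators cancel down to a single $t_i^{\pm1}$, which gives the bound. ∎

The next lemma superimposes two decompositions.

**Lemma 6.** *Let $S$ have one boundary circle. Let $\{P_i\}$ be a bunch for an arc system $\mathcal A$. Let $\{P'_j\}$ be a bunch, with loads $v_j$, for the letter arcs of a map reading $K$ on $\partial S$. Suppose both have defect $0$. Let $n_{ij}\ge0$ be integers whose row sums are the genera of the $P_i$ and whose column sums are the genera of the $P_j'$.*

*Then there is $\varphi$ with $\varphi(\partial S)=K$ such that, for an arc $a\in\mathcal A$ with $\lambda_i$ segments in $P_i$, its loops satisfy*
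$$|\varphi(a)|\le8\sum_{i,j}\lambda_iN(n_{ij})v_j+O\Big(\big(1+\textstyle\sum\lambda_i\big)T\Big),\qquad T=|K|+\textstyle\sum v_j.$$

*Proof.* The word $K_j$ read on $\partial P'_j$ has length at most $2v_j$, and is a product of as many commutators as the genus of $P_j'$. Also $K$ is a product of conjugates of the $K_j$. Lemma 1 with $g=0$ gives, after renumbering,
$$K=t_0K_1t_1K_2\cdots K_rt_r,\qquad t_0\cdots t_r=1,\qquad \sum|t_j|\le2T.$$

Number the $P_i$ by applying Lemma 4 to their complement. Fix a chain for each $K_j$. Let $W_i$ be the product above with each $K_j$ replaced by the term of its chain with index $n_{1j}+\dots+n_{ij}$. Then $W_0=K$, the last $W_i$ is $1$, and $|W_i|=O(T)$.

The element $W_{i-1}W_i^{-1}$ has a factorization as in Lemma 5. Its $j$th factor is a product of $n_{ij}$ commutators and has length at most $4v_j$, and the connecting words have total length $O(T)$. Use Lemma 5 to define $\varphi$ on $\pi_1P_i$ with this boundary value.

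These maps define $\varphi$ on the free product $\pi_1S$. They send $d_1\cdots d_i$ to $KW_i^{-1}$. So each of the $1+\sum\lambda_i$ parts of $a$ outside the pieces contributes $O(T)$, by Lemma 4. ∎

## 5. Short subgraphs of large genus

It is essential that the constant in the next lemma is less than $1/2$. The proof gives any constant greater than $1/(3\ln2)=0.480\ldots$

**Lemma 7.** *For every $\varepsilon_1>0$ there is $\varepsilon_0>0$ with the following property. Every ribbon graph of sufficiently large genus $g$, with nonnegative edge lengths of sum $\Lambda$, has a subgraph of genus $\varepsilon g$ and length at most $0.49\,\varepsilon\ln(1/\varepsilon)\Lambda$, for some $\varepsilon\in[\varepsilon_0,\varepsilon_1]$.*

*Proof.* Give each component one boundary circle, prune leaves, suppress vertices of degree two, and split larger vertices by edges of length $0$. We get a cubic graph $\Gamma$ with at most $3n$ edges, whose cycle space is non-degenerate of dimension $n=2g$. Scale so that $\Lambda=n$; the case $\Lambda=0$ is trivial. Excess genus in a subgraph can always be removed by deleting edges.

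Fix a small absolute $\delta$ with $M=1/\delta$ an integer. Choose integers $\gamma_0\ll\ell_0\ll\gamma_1\ll\ell_1\ll\dots\ll\gamma_M$, each sufficiently large in terms of $\delta$, $\varepsilon_1$ and its predecessors, with $4\mid\ell_i$. Constants in $O(\delta)$ are absolute.

*Step 1: separating scales.* Delete the at most $\delta n$ edges longer than $M$. Let $Z_i$ be the span of the remaining cycles with at most $\gamma_i$ edges. Choose $i$ with $\dim Z_{i+1}-\dim Z_i\le\delta n$, and put $Z=Z_i$, $\gamma=\gamma_i$, $\ell=\ell_i$. Call these simple cycles with at most $\gamma$ edges *short*. The letter $C$ denotes constants depending only on $\gamma$ and $\delta$.

Suppose the form on $Z$ has rank greater than $\delta n$. Take a maximal family of mutually disjoint pairs of short cycles, each pair having intersection number $1$. The short cycles avoiding the family are pairwise orthogonal, and each pair meets at most $C$ short cycles. So there are at least $n/C$ pairs. Each has positive genus and length at most $2M\gamma\ll\ell$, so any $\lceil2^{-\ell}g\rceil$ of them prove the lemma.

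Assume now that the rank is at most $\delta n$. Delete $\dim Z_{i+1}$ edges so that the remaining cycle space is a complement to $Z_{i+1}$. The girth then exceeds $\gamma_{i+1}$. Repeatedly delete vertices of degree at most one, and chains of more than $M$ edges whose inner vertices have degree two. This loses at most $3\delta n$ dimensions.

What remains is a subdivision of a cubic graph $\Delta$. Each edge of $\Delta$ consists of at most $M$ edges of $\Gamma$, and the girth of $\Delta$ exceeds $10\ell$. The space $H_1(\Delta)+Z$ has codimension at most $5\delta n$ in $H_1(\Gamma)$.

Let $\nu$ be the number of vertices of $\Delta$. It has at most $\delta\nu$ components. Let $d$ be the rank of the pairing between $Z$ and $H_1(\Delta)$. Elements of the radical of $Z$ that are orthogonal to $H_1(\Delta)$ form a space of dimension at most $5\delta n$. So $d\ge\dim Z-6\delta n$, and
$$\nu/2+d\ge(1-O(\delta))n.\tag{4}$$
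Since $d\le\dim H_1(\Delta)$, we also have $\nu\ge n/2$.

*Step 2: paths crossing short cycles.* For a short cycle $\sigma$ and an edge of $\Delta$, let $c_\sigma$ count, modulo $2$, the half-edges of $\Gamma$ in that edge which are attached to $\sigma$ on its left. The cochain $c_\sigma$ is supported on at most $\gamma$ edges, and its value on a cycle is the intersection number with $\sigma$. Put $j=\lceil\log_2\gamma\rceil+1$ and $\rho=M(j+2)$.

By a *path* we now mean a non-backtracking path of $\ell$ edges in $\Delta$. Its *middle* is obtained by removing $\ell/4$ edges at each end. A path $P$ is *marked* if $c_\sigma(P)=1$ for some short $\sigma$ within $\rho$ edges of $\Gamma$ of its middle. We claim that the proportion $\mu$ of marked paths satisfies
$$\mu\ge2d/\nu-O(\delta).\tag{5}$$

A *$\sigma$-exit* from a directed edge $e$ is a non-backtracking continuation by $j$ or $j+1$ edges, after which the support of $c_\sigma$ cannot be met within $\ell$ further steps. Exits with $j$ edges exist, because $2^j>\gamma$ and the girth is large. Call $e$ *ambiguous* if, for some $\sigma$, two $\sigma$-exits from $e$ have different values of $c_\sigma$. Otherwise let $\psi_\sigma(e)$ be the common value. If $f$ can follow $e$ and neither is ambiguous, then
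$$\psi_\sigma(e)=c_\sigma(f)+\psi_\sigma(f).\tag{6}$$

Let $X_t$ be the set of directed edges from which an ambiguous edge can be reached in at most $t$ steps. Choose $t\le3M$ with $|X_{t+1}\setminus X_t|\le\delta\nu$, and put $X=X_t$. Every directed edge has two successors and two predecessors. So at most $2\delta\nu$ transitions enter $X$, and equally many leave it.

Call a vertex *full*, *empty* or *mixed* according as all, none or some of its six directed edges lie in $X$. The six transitions at a vertex join these edges in a hexagon, so there are at most $4\delta\nu$ mixed vertices.

By (6), at an empty vertex $\psi_\sigma$ takes the same value on all three incoming edges. These values exhibit $c_\sigma$ as a coboundary on the subgraph induced by the empty vertices. So $d$ is at most the codimension of the cycle space of that subgraph. If there are $R$ full vertices, this codimension is at most $R/2+O(\delta\nu)$, since no full vertex is adjacent to an empty one. Therefore
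$$|X|/3\nu\ge R/\nu\ge2d/\nu-O(\delta).$$

A uniformly random directed path is a stationary Markov chain. So with probability at least $|X|/3\nu-\delta$, at least $\delta\ell/4$ edges of its second quarter lie in $X$. At each such time, given the past, the following has probability at least $2^{-(t+j+1)}$: the path proceeds to an ambiguous edge, then takes a $\sigma$-exit that makes its total $c_\sigma$-value $1$. The path is then marked, whatever happens later. Make these trials at least $t+j+2$ steps apart. Since $\ell$ is large, the probability of having that many visits and no success is at most $\delta$. This proves (5).

*Step 3: a random subgraph.* We use Erdős's deletion method. There are $D=3\cdot2^{\ell-1}$ paths from each vertex. Put $p=\delta^{M+1}$ and $\theta=M/(pD)$. Select each vertex independently with probability $\theta$. Then select each path with both ends selected independently with probability $p$. The expected number of selected paths is $Q=M\theta\nu/2$, and that of selected vertices is $2\delta Q$. Regard the selected paths as the edges of a simple graph $G$.

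Let *near* mean within $2(\rho+\gamma)$ edges of $\Gamma$. Discard a selected path $P$ in any of three cases.

1. *$P$ lies on a cycle of $G$ of length at most $M$.* Given that $P$ is selected, this has probability at most $\sum_{r=3}^M(D\theta)^{r-2}p^{r-1}\le M^Mp=\delta$.
2. *A selected path with no end in common with $P$ comes near $P$.* This has probability at most $C\ell^2D\theta^2p$.
3. *Another selected path $P'$ with an end in common with $P$ comes near the middle of $P$.* The expected number of ordered pairs with a common end is at most $2MQ$. For fixed $P'$ and a fixed common end, the proportion of offending $P$ is at most $C\ell2^{-\ell/4}$, by the girth condition.

For large $\ell$, the expected number of discarded paths is thus at most $2\delta Q$. The average length of a path is at most $2\ell n/(3\nu)$, because all edges of $\Delta$ lie on equally many paths.

Each of these counts, and the total length, is a sum of bounded variables, each independent of all but a bounded number of the others. For large $g$, Chebyshev's inequality gives an outcome in which all of them are within $\delta Q$ of their means.

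Let $H$ be the union of the retained paths and one witnessing short cycle $\sigma_P$ for each retained marked path $P$. Its length is at most $(1+O(\delta))\,2\ell nQ/(3\nu)$.

The retained paths meet only in small trees around their ends. Contracting these trees gives a ribbon structure on the corresponding subgraph of $G$. The cycles $\sigma_P$ are disjoint from one another, and each is disjoint from all retained paths except $P$.

Let $q_1$ and $q_0$ count the marked and unmarked retained paths, and let $v$ count the selected vertices. The $\sigma_P$ span an isotropic space, whose pairing with the cycles formed by the paths has rank at least $q_1-v$. The cycles formed by unmarked paths are orthogonal to this space. Those paths form a ribbon graph of girth greater than $M$, so by Euler's formula their form has rank at least $q_0-v-2q_0/M$. A block triangular Gram matrix now gives
$$2\,\mathrm{genus}(H)\ge2(q_1-v)+q_0-v-2\delta q_0\ge(1+\mu-O(\delta))Q.$$

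By (4) and (5), the genus is at least $(1-O(\delta))nQ/\nu=(1-O(\delta))M\theta g$. Reduce it to an integer $\varepsilon g$ of this form. Then $\ln(1/\varepsilon)\ge\ell\ln2-C$, and the length is at most $(\frac13+O(\delta))\,\varepsilon\ell\Lambda$. Since $1/(3\ln2)<0.49$, this proves the lemma. Only finitely many values of $\ell$ occur, which gives $\varepsilon_0$. ∎

**Corollary 1.** *For every $\eta\in(0,1)$ there is $C_\eta$ such that, for each $\varepsilon\in(0,1]$, every such graph of sufficiently large genus $g$ has a subgraph of genus at least $\varepsilon g$ and length at most $C_\eta\varepsilon^{1-\eta}\Lambda$.*

*Proof.* Choose $\varepsilon_1$ so that $\ln(1/x)\le x^{-\eta}$ for $x\le\varepsilon_1$. Apply Lemma 7 repeatedly while the genus exceeds $\varepsilon g/\varepsilon_0$. ∎

## 6. Windows on the boundary

Let $S$ have genus $g$ and one boundary circle. A *basis* is a set $X$ of $2g$ disjoint arcs that cut $S$ into a disc, each belonging to the given system or disjoint from it. It is a basis of $H_1(S,\partial S)$. Two of its arcs have intersection number $1$ exactly when their ends alternate. Call a subset *non-degenerate* or *isotropic* if its span is.

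For non-degenerate $Y\subset X$, removing a thin neighbourhood of $\partial S\cup Y$ leaves a piece $S_Y$ of genus $g-|Y|/2$. Each arc has at most one segment in $S_Y$, whose class is the orthogonal projection along $Y$. Thus $X\setminus Y$ is a basis of $S_Y$. If $Y$ is a maximal non-degenerate subset of some $U\subset X$, then $U\setminus Y$ is isotropic in $S_Y$.

Let $I\subset X$ be isotropic, and cut $\partial S$ into $k$ intervals. We refine this partition. For each pair of intervals joined by arcs of $I$, take the two smallest subintervals containing the ends of those arcs, and call their union a *block*. Each remaining subinterval is also a block.

Since the arcs of $I$ do not alternate, the blocks are disjoint, and each arc of $I$ has both ends in one block. The joined pairs form an outerplanar graph, so there are at most $7k$ blocks. A *window* is a union of at most two blocks. It has at most four intervals.

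**Lemma 8.** *Let $Y$ be non-degenerate and let $\Omega_1,\dots,\Omega_q$ be disjoint windows. Suppose each arc of $Y\setminus I$ has both ends in one of them. Then each $\Omega_i$ gives a bunch in which an arc has at most as many segments as it has ends in $\Omega_i$. Its genus is at most the number of arcs of $Y\setminus I$ ending in $\Omega_i$. Together with $S_Y$, these bunches form a bunch of defect at most $3q$.*

*Proof.* Push the intervals of $\Omega_i$ slightly into $S$, and join them by the arcs of $Y$ that end there. Thickening this graph as in Section 4 gives the required bunch. The bound on its genus holds because $I$ is isotropic.

The cycle spaces of these $q$ graphs are mutually orthogonal. The remaining arcs of $Y$ span an isotropic space orthogonal to all of them. The sum of these spaces has codimension at most $3q$ in the span of $Y$, so the form on it has rank at least $|Y|-6q$. Hence the graphs have total genus at least $|Y|/2-3q$. ∎

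**Lemma 9.** *Let $k\ge100$, and let $g$ be sufficiently large in terms of $k$. Every arc system on a piece of genus at most $g$ has a bunch of defect $O(k^2\log k)$, with all pieces of genus at most $g/k^2$, in which each arc has $O(k\log k)$ segments.*

*Proof.* We maintain a current piece with basis $I\sqcup U$, where $I$ is isotropic and initially empty. Put $m=|U|\le2g$.

While $m>g/k^2$, cut the boundary into $k$ intervals, each containing at most $3m/k$ ends of $U$, and form blocks. Choose $q=\lfloor k/24\rfloor$ disjoint windows successively. A window contains at most $12m/k$ ends of $U$. So at each choice at least $m/2$ arcs of $U$ avoid the earlier windows. Some new window therefore contains both ends of $\lceil m/(100k^2)\rceil$ of them. Select exactly that many, and let $U'$ be the set of all selected arcs.

Apply Lemma 8 to a maximal non-degenerate subset $Y$ of $I\cup U'$. Continue in $S_Y$, with $(I\cup U')\setminus Y$ in place of $I$ and $U\setminus U'$ in place of $U$.

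This round decreases $m$ by a fraction at least a constant times $1/k$, and gives each arc at most two segments in the window pieces. After $O(k\log k)$ rounds we have $m\le g/k^2$. The current piece then has genus $h\le m$, since $2h=|I|+m$ and $|I|\le h$. It is the last piece of the bunch. ∎

**Lemma 10.** *There is an absolute $c>0$ such that every system of $V\ge200$ arcs on a piece has a bunch of defect at most $6$ and load at most $2V$, in which each piece has load at most $(1-c)V$.*

*Proof.* Separating arcs are dual to bridges of the spine, and deleting bridges does not change the genus. So any piece contains a bunch of the same genus whose load is at most the number of its non-separating segments. We may therefore assume that at least $V/2$ arcs are non-separating.

Give each nonzero homology class a weight equal to the number of arcs in it. Any $r$ arcs in distinct nonzero classes span a space of dimension at least $r/3$. Indeed, if they cut the surface into $b\ge2$ parts, each part is separated from the others by at least three of them. So $b\le2r/3$, while the dimension is $r-b+1$. The greedy algorithm now gives a basis $X$ of weight at least $V/6$.

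Below we always start from $100$ intervals, each containing at most $V/40$ ends of arcs. The resulting window pieces have total load at most $V/10$. We write $c_1,c_2$ for positive absolute constants.

First take $I$ empty. Some window contains both ends of a set $U\subset X$ of weight at least $c_1V$. Apply Lemma 8 to a maximal non-degenerate $Y\subset U$. Arcs homologous to an arc of $Y$ disappear or become separating in $S_Y$. If $Y$ has at least half the weight of $U$, the first paragraph, applied to $S_Y$, finishes the proof.

Otherwise $I=U\setminus Y$ is isotropic in $S_Y$ and has weight at least $c_1V/2$. Form blocks for $I$ in $S_Y$. The pairing of $I$ with the other basis arcs has full row rank. Take a nonsingular square submatrix, and group its columns according to a window containing both ends of the arc. By Laplace expansion, $I$ can be partitioned so that each part pairs nonsingularly with one group.

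The heaviest part has weight at least $c_2V$, and its union with the corresponding group is non-degenerate. Apply Lemma 8 to this union, and then the first paragraph to the remaining piece. ∎

## 7. Proof of Theorem 2

**Proposition 1.** *The sequence $N(g)$ is bounded.*

*Proof.* Let $\mathcal A$ be an arc system on $S$, of genus $g$ with one boundary circle. Let $K$ be a product of $g$ commutators, and take its $V=|K|/2$ letter arcs. We will fix a large absolute constant $k$, and write $C_k$ for constants depending on it.

We may assume that $g$ and $V$ are large in terms of $k$. Indeed, if $V$ is bounded, so is the commutator length of $K$, and Lemma 5 applies to $K=K\cdot1$.

*Step 1: the letter arcs.* Put $\alpha=0.49\,\varepsilon\ln(1/\varepsilon)$. Consider a bunch of genus $h$ and load $v$. Apply Lemma 7 to the union of the spines of its pieces, and complete the resulting bunch inside each piece. This replaces it, with no defect, by two bunches. Their genera are $\varepsilon h$ and $(1-\varepsilon)h$, and their loads are at most $\alpha v$ and $(1+\alpha)v$.

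The function of $\tau$
$$\varepsilon^{1-0.505\tau}\alpha^\tau+(1-\varepsilon)^{1-0.505\tau}(1+\alpha)^\tau$$
equals $1$ at $\tau=0$. Its derivative there is at most
$$\varepsilon\big(-0.005\ln(1/\varepsilon)+\ln\ln(1/\varepsilon)+1\big).$$
Fix $\varepsilon_1<1/2$ so small that this is negative for all $\varepsilon\le\varepsilon_1$. By compactness there is $\tau\in(0,1)$ for which the function is at most $1$ throughout $[\varepsilon_0,\varepsilon_1]$. So the sum of $h^{1-0.505\tau}v^\tau$ over all bunches does not increase under our replacement.

Starting from $S$, keep replacing bunches of genus greater than $g/k^2$. The final bunches have genera between $\varepsilon_0g/k^2$ and $g/k^2$. There are $O(\log k)$ generations, so the total load is at most $k^{O(1)}V$.

Call a final bunch *regular* if its load is at most $k^{-1.005}V$. Any other final bunch satisfies
$$h^{1-0.505\tau}v^\tau\ge k^{\beta}\,(h/g)\,g^{1-0.505\tau}V^\tau,\qquad \beta=0.005\tau.$$
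Hence the irregular bunches have total genus at most $k^{-\beta}g$.

Apply Lemma 10 repeatedly to those of their pieces whose load exceeds $V/k$. After $O(\log k)$ generations no such piece remains. The total load is still $k^{O(1)}V$, and the defect is at most $C_k$. Group the resulting pieces into *exceptional* bunches $E_1,\dots,E_J$, each of load at most $2V/k$. We have $J\le k^B$, with $B$ independent of $k$. Finally, complete the whole family by one piece of genus at most $C_k$.

*Step 2: the system $\mathcal A$.* Let $e_j$ be the genus of $E_j$, and put $x_j=\max(e_j/g,\,k^{-B-1})$. Then $\sum x_j\le2k^{-\beta}$.

Make a spine of $\mathcal A$ cubic, as in Lemma 7. It has at most $6g$ edges, and each arc crosses it at most once. Give all its edges length $1$. Take $\eta=\beta/(2B+2)$, and choose vertex-disjoint subgraphs $H_1,\dots,H_J$ of genera $e_1,\dots,e_J$ successively.

As long as the unused graph has genus at least $g/2$, Corollary 1 provides $H_j$ with at most
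$$12C_\eta x_j^{1-\eta}g\le12C_\eta k^{\beta/2}x_jg$$
edges. For large $k$ these numbers sum to less than $g/10$. Deleting the vertices of all the $H_j$ then removes fewer than $g/2$ edges, so the condition on the unused graph persists.

Each arc of $\mathcal A$ has at most one segment in all the bunches given by the $H_j$. Complete them by one piece, in which each arc has at most two segments. Replace that piece by the *ordinary* pieces of Lemma 9. Complete again by a piece of genus at most $C_k$.

*Step 3: matching.* Choose the numbers $n_{ij}$ of Lemma 6 so that the bunch from $H_j$ is matched with $E_j$. List the other pieces on each side, keeping each regular bunch together, and match their handles in order.

An ordinary piece has genus at most $g/k^2$, so it is matched with at most $2+1/\varepsilon_0$ regular bunches. Terms involving either of the two final completing pieces have $n_{ij}\le C_k$. All $n_{ij}$ are less than $g$, and $T\le C_kV$. Lemma 6 gives
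$$|\varphi(a)|\le C'\big(k\log k\cdot k^{-1.005}+k^{-1}\big)N(g-1)V+C_kV,$$
where $C'$ is independent of $k$.

Fix $k$ so large that the coefficient of $N(g-1)V$ is at most $1$. For large $g$ we obtain
$$N(g)\le\max\{N(g-1),\ \tfrac12N(g-1)+C_k\}.$$
Thus $N$ is bounded. ∎

By Section 2, Theorem 2 is a special case of the following statement.

**Proposition 2.** *Let $\mathcal A$ be an arc system on any compact connected surface $S$. Let $f$ be a map from $S$ to the rose that reads $s$ letters on $\partial S$ and sends the ends of the arcs to the vertex. Then some map with the same boundary values reads an element of length at most $\kappa s$ on every arc.*

*Proof.* First let $S$ be oriented. Take a piece $P$ carrying its whole genus, in which each arc has at most one segment. Apply Lemma 4 to the complement, with $\partial_0=\partial P$, and let $C_j$ be the word on the $j$th circle.

The map $f$ shows that the orientable equation (1) with these coefficients is solvable. By Lemma 1 and (2), there are $z_j$ of length at most $2s$ such that all partial products of the $z_j^{-1}C_jz_j$ have length at most $3s$. The full product is a product of $\mathrm{genus}(P)$ commutators.

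Give the base paths the values $z_j^{-1}$, and extend over $P$ by Proposition 1. Each arc is a product of a bounded number of boundary paths, base paths and partial products, and at most one loop of a segment in $P$. So its length is $O(s)$.

Now let $S$ be non-orientable. We cut along an orienting curve, following an idea of [11]. Fix an orientation of each boundary circle. For any arc system, the complement of a spine consists of collars, which we orient accordingly. Keep an edge single if the orientations on its two sides disagree, and double it otherwise.

The resulting graph is connected and has even degrees. Resolve its vertices without crossings, and reconnect adjacent strands belonging to different components. This gives one simple closed curve, which crosses each arc at most twice. Its complement is oriented compatibly with $\partial S$, and the orientation reverses across the curve. The complement is connected, since otherwise $S$ would be orientable.

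Construct such curves for $\mathcal A$ and for the letter arcs of $f$. The Euler characteristic determines the genus of the cut surface and whether it has one or two new boundary circles. So, by the classification of surfaces, a homeomorphism fixing $\partial S$ pointwise takes one curve to the other.

We may therefore replace $f$ by a map that reads at most $s$ letters on the curve for $\mathcal A$, and sends its crossings with $\mathcal A$ to the vertex. Cut along that curve. The boundary now carries at most $3s$ letters, and each arc has at most three parts. The oriented case finishes the proof. ∎

## 8. Proof of Theorem 3

Put the graphs in general position, and remove small discs around all their vertices. The edges of $G_1$ and $G_2$ become arc systems $\mathcal A$ and $\mathcal B$ on a surface $S$. We may assume $\mathcal B$ is nonempty.

Add auxiliary arcs to $\mathcal B$ until $S$ is cut into discs, and let $L\ge1$ be at least their number. Replace each original arc of $\mathcal B$ by $L$ parallel copies. Co-orient all these arcs and label them by distinct letters. The resulting system $\mathcal B^+$ defines a map to a rose with $s\le4L|\mathcal B|$.

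Take a map given by Proposition 2, reading reduced words on the arcs of $\mathcal A$. Its letter arcs $\mathcal B'$ cross each arc of $\mathcal A$ at most $\kappa s$ times. Since the labels are distinct, $\mathcal B'$ has the same pairs of ends as $\mathcal B^+$, with the same co-orientations. So the neighbourhoods of $\partial S\cup\mathcal B^+$ and $\partial S\cup\mathcal B'$ are homeomorphic relative to $\partial S$.

The complement of the first consists of discs. The complement of the second has the same Euler characteristic and the same number of boundary circles, so it also consists of discs. Hence a homeomorphism $h$ fixing $\partial S$ takes $\mathcal B^+$ to $\mathcal B'$.

Remove bigons by an isotopy, which increases no crossing number. Each arc of $\mathcal A$ now crosses all $L$ copies of an arc equally often. It therefore crosses $h(\mathcal B)$ at most $\kappa s/L\le4\kappa|\mathcal B|$ times. Extend $h$ by the identity over the removed discs. ∎
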